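\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bd}{\mathbf d}
\newcommand{\bk}{\mathbf k}
\newcommand{\La}{\Lambda}
\newcommand{\es}{\varnothing}

\begin{document}

\title{Descent models and multiplicity one for finite symplectic groups}
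\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peng and Wang used the descent method to compute wavefront sets and to prove
multiplicity one for three classes of representations of $\Sp_{2n}(\Fq)$, with
$q$ large. Wang later computed all wavefront sets by descent in large
characteristic. In that generality the multiplicities are powers of $2$.

We refine the descent by recording a Lusztig series at each step. For every odd
$q$, every irreducible representation occurs exactly once in one of the
resulting models, and all other constituents of that model have strictly larger
wavefront set. We also show that descent computes the wavefront set for every
odd $q$. As an application, all blocks of $\Sp_{2n}(\Fq)$ at odd primes not
dividing $q$ have unitriangular decomposition matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Fq$ be a finite field of odd characteristic $p$, and put
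$G_n=\Sp_{2n}(\Fq)$. We impose no other condition on $p$ or $q$. Complex
representations are identified with their characters, and $\langle\ ,\ \rangle$
is the usual inner product. The set $\Irr(G_n)$ is the disjoint union of the
Lusztig series $\cE(G_n,s)$, indexed by the semisimple classes $s$ of
$\SO_{2n+1}(\Fq)$.

Kawanaka attached a generalized Gelfand--Graev representation (GGGR) to each
rational nilpotent orbit. Given $\pi\in\Irr(G_n)$, there is a unique largest
geometric orbit $\cO_\pi$ having a GGGR that contains $\pi$ \cite{L2,T}. This
orbit is the \emph{wavefront set} of $\pi$. The descent method of Ginzburg,
Rallis and Soudry \cite{GRS}, and the conjectures of Jiang, Liu and Zhang
\cite{JLZ}, suggest reading it from successive Fourier--Jacobi coefficients.
The following is known over finite fields.

(1) \textbf{Three special cases.} For large $q$, Peng and Wang \cite{PW} treat
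the representations whose parameter $s$ (A) does not involve the eigenvalues
$\pm1$, or (B) involves only $1$ or only $-1$, and also (C) the cuspidal
representations. They compute $\cO_\pi$ by descent, under an extra hypothesis in
Case (A). They prove that $\pi$ has multiplicity at most one in the GGGRs given
by descent, under an extra hypothesis in Case (B).

(2) \textbf{Large characteristic.} For $p>3(2n-1)$, Wang \cite{W3} determines by
descent all rational orbits whose GGGR contains a given $\pi$, and he also treats
orthogonal groups. He shows that the nonzero multiplicities over $\cO_\pi$ are
powers of $2$. Li and Wang \cite{LiW} study the degrees and leading terms of
generalized Whittaker multiplicities.

Multiplicity one in GGGRs therefore does not extend to all $\pi$. Moreover, one
GGGR usually contains many representations with the same wavefront set. We show
that a refinement of the descent removes both difficulties, in every odd
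characteristic.

\subsection{Main results}

For $k\ge0$ and $a\in\Fq^\times$, let $\FJ_{k,a}$ be the Fourier--Jacobi functor
from representations of $G_n$ to those of $G_{n-k}$, and let $I_{k,a}$ be its
adjoint (Section \ref{sec5}). A \emph{descent sequence} of $\pi$ is a sequence
of irreducible representations $\pi=\pi_0,\pi_1,\dots,\pi_h$, where
$\pi_i\subset\FJ_{k_i,a_i}(\pi_{i-1})$ and $\pi_h$ is the trivial
representation $\mathbf 1$ of $G_0$. Its \emph{index} is
$\bk=(k_1,\dots,k_h,0,\dots)$, which need not be a partition. We write
$\bk\le\bk'$ if $k_1+\dots+k_j\le k'_1+\dots+k'_j$ for all $j$.

\begin{theorem}\label{main1}
Let $q$ be odd and $\pi\in\Irr(G_n)$. The indices of the descent sequences of
$\pi$ have a greatest element $\ell(\pi)$, given by \eqref{ell}. The partition of
$\cO_\pi$ is obtained from $2\ell(\pi)$ by replacing each pair of consecutive
terms $(2j,2j+2)$ by $(2j+1,2j+1)$.
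\end{theorem}

In the notation of \cite{PW}, $2\ell(\pi)$ is $\hat\ell(\pi)$. Compared with
\cite{W3}, what is new in Theorem \ref{main1} is the absence of a bound on $p$.

A \emph{descent datum} is a sequence $\bd=(s_0;a_1,s_1;\dots;a_h,s_h)$, where
$a_i\in\Fq^\times$, $s_i$ is a semisimple class of $\SO_{2n_i+1}(\Fq)$, and
$n=n_0\ge n_1\ge\dots\ge n_h=0$. Its index is given by $k_i=n_{i-1}-n_i$. Let
$\pr_s$ be the projection onto the Lusztig series of $s$. The \emph{descent
model} of $\bd$ is the representation
\[
\Gamma_\bd=\pr_{s_0}\,I_{k_1,a_1}\,\pr_{s_1}\,I_{k_2,a_2}\cdots
\pr_{s_{h-1}}\,I_{k_h,a_h}(\mathbf 1)
\]
of $G_n$. If $\bk$ is a partition and $p$ is large, the composition lemma of
\cite[Section 7]{PW} shows that $\Gamma_\bd$ is a direct summand of a GGGR of
type $2\bk$. We do not use this fact.

\begin{theorem}\label{main2}
Let $q$ be odd.

(i) Let $\bd$ be a descent datum of index $\bk$. Every irreducible constituent
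$\pi$ of $\Gamma_\bd$ satisfies $\ell(\pi)\ge\bk$. At most one satisfies
$\ell(\pi)=\bk$, and it has multiplicity one.

(ii) For every $\pi\in\Irr(G_n)$ there is a descent datum $\bd$ of index
$\ell(\pi)$ such that
\[
\Gamma_\bd=\pi+\sum_{\cO_{\pi'}>\cO_\pi}c_{\pi'}\,\pi',
\]
where $>$ is the strict closure order.
\end{theorem}

Thus every irreducible representation has a multiplicity one model, and the model
determines the representation.

\begin{example}
Let $\sigma$ be a character of $\Fq^\times$ with $\sigma^2\ne1$, and let
$\pi\in\Irr(G_2)$ be parabolically induced from the representation
$\sigma\otimes 1$ of $\GL_1\times G_1$. This representation is mentioned in
\cite[Section 6]{PW} and lies outside Cases (A), (B), (C). Here
$\ell(\pi)=(1,1)$. By Mackey theory $\FJ_{1,a}(\pi)$ is the Weil representation
$\omega_{-a}$ of $G_1$, so $\pi$ occurs twice in $I_{1,a}I_{1,-a}(\mathbf 1)$.
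The two constituents of $\omega_{-a}$ lie in different Lusztig series. They give
two descent models, each containing $\pi$ once.
\end{example}

Theorem \ref{main2} has a consequence for modular representations.

\begin{theorem}\label{main3}
Let $q$ be odd and let $r\nmid 2q$ be a prime. Let $\mathcal B$ be the union of
the series $\cE(G_n,s)$ with $s$ of order prime to $r$. There is a bijection
$\pi\mapsto\varphi_\pi$ from $\mathcal B$ onto the set of irreducible
$r$-modular Brauer characters of $G_n$ such that, on $r$-regular elements,
\[
\pi=\varphi_\pi+\sum_{\pi'\in\mathcal B,\ \cO_{\pi'}<\cO_\pi}
d_{\pi,\pi'}\,\varphi_{\pi'}\qquad(\pi\in\mathcal B).
\]
In particular, every $r$-block of $G_n$ has a unitriangular decomposition matrix.
\end{theorem}

For unipotent blocks, unitriangularity was conjectured by Geck and proved by
Brunat, Dudas and Taylor \cite{BDT}. Like them, we deduce it from projective
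characters of Gelfand--Graev type. To our knowledge it was open for the
non-unipotent isolated blocks of $G_n$. It appears as a hypothesis in \cite{Li}.

The proofs rest on a formula for all Fourier--Jacobi multiplicities (Theorem
\ref{ggp} and Proposition \ref{caseA}). For large $q$ such a formula is due to
Wang \cite{W1,W2} (see also \cite[Section 6]{PW}), and we take from \cite{W1}
the idea of using see-saw identities. To reach every odd $q$, we use see-saw
identities in all coranks together with a uniqueness argument, and we let the
eigenvalue $1$ play the role of an auxiliary eigenvalue in general position. The
main external input is the description of the finite theta correspondence by Pan
\cite{P1} and by Ma, Qiu and Zou \cite{MQZ}.

Sections \ref{sec2} and \ref{sec3} contain the combinatorics and the Lusztig
parametrization. Section \ref{sec4} classifies representations by theta
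correspondence. Section \ref{sec5} proves the multiplicity formula, and Section
\ref{sec6} computes first descents. The three theorems are proved in Section
\ref{sec7}.

\section{Preliminaries}\label{sec2}

\subsection{Partitions}
For a partition $\alpha$, let $\alpha^t$ be its transpose. Let $\bar\alpha$ and
$\alpha^{-1}$ be obtained by deleting its first row and its first column,
respectively. We use the Schur functions $s_\alpha$, the power sums $p_j$ and the
Hall inner product. We write $f^\perp$ for the adjoint of multiplication by $f$.
Put $H(z)=\sum_i s_{(i)}z^i$ and $E=\sum_i s_{(1^i)}$. By Pieri's rules these add
horizontal and vertical strips, respectively. We also have \cite[I.5]{Mac}
\begin{equation}\label{comm}
E^\perp H(z)=(1+z)H(z)E^\perp,\qquad H(1)^\perp p_j=(p_j+1)H(1)^\perp .
\end{equation}

\subsection{Symbols}
We write a Lusztig symbol as $\La=(D;\alpha,\beta)$, where $D\in\mathbb Z$ is its
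defect and $(\alpha,\beta)$ is its bipartition. Put
\begin{gather*}
\rk\,\La=|\alpha|+|\beta|+\lfloor D^2/4\rfloor,\qquad
\|\La\|=2|\alpha|+2|\beta|+D^2/2,\\
\La^t=(-D;\beta,\alpha),\qquad \La^*=(D;\beta^t,\alpha^t).
\end{gather*}
We call $\|\La\|$ the \emph{size}. The map $\La\mapsto\La^*$ corresponds to
Alvis--Curtis duality. The trivial and Steinberg characters of
$\SO_{2j+1}(\Fq)$ have symbols $(1;(j),\es)$ and $(1;\es,(1^j))$.

The \emph{entries} of $\La$ are the numbers $2\alpha_i-2(i-1)+D$ and
$2\beta_i-2(i-1)-D$ for $i\ge1$. We list them with multiplicity as
$y_1(\La)\ge y_2(\La)\ge\cdots$. Symbols with the same entries form a
\emph{family}. The family of $\La$ contains $\La^t$, and it determines $\rk\,\La$
and the family of $\La^*$. Define
\[
\ell_i(\La)=\big\lfloor (y_i(\La^*)+i-1)/2\big\rfloor .
\]
Then $((\ell_1,\ell_3,\dots),(\ell_2,\ell_4,\dots))$ is the bipartition of the
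special symbol, of defect $1$ or $0$, in the family of $\La^*$. Hence
$\ell_i(\La)\ge0$ and $\sum_i\ell_i(\La)=\rk\,\La$.

\subsection{Two relations}
For $\La=(D;\alpha,\beta)$ and $\La'=(D';\alpha',\beta')$, write
\begin{align*}
\La\sim\La'&\quad\text{if $D+D'=1$ and $\alpha/\beta'$, $\alpha'/\beta$ are
horizontal strips},\\
\La\Rightarrow\La'&\quad\text{if $D'=D-1$ and $\alpha'/\alpha$, $\beta/\beta'$ are
vertical strips}.
\end{align*}
The first relation is symmetric. The second is equivalent to
$\La'^t\Rightarrow\La^t$. The next lemma follows directly from the definitions.

\begin{lemma}\label{low}
Put $u(\La)=2\alpha_1+D-\frac12$. Among the symbols $\La'\sim\La$ there is a
unique one of least size, namely $\La^\downarrow=(1-D;\beta,\bar\alpha)$. Its size
is $\|\La\|-u(\La)$. Its entries are obtained from those of $\La$ by deleting
$2\alpha_1+D$ and adding $1$ to the others. The symbol $\La$ is determined by
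$\La^\downarrow$ and $\|\La\|$. If $\|\La\|>0$, then $u(\La)>0$ or $u(\La^t)>0$.
\end{lemma}

Put $\partial\La=(D-1;\alpha,\beta^{-1})$. Then $\La\Rightarrow\partial\La$, and
$\La$ is determined by $\partial\La$ and $\rk\,\La$. Call $\La$ \emph{oriented}
if $y_1(\La^*)=2\beta^t_1+D$. At least one of $\La$ and $\La^t$ is oriented.

\begin{lemma}\label{inter}
If $\La\Rightarrow\La'$, then $\ell_i(\La')\ge\ell_{i+1}(\La)$ for all $i$.
Equality holds for all $i$ if and only if $\La$ is oriented and
$\La'=\partial\La$.
\end{lemma}

\begin{proof}
We have $\alpha'\supset\alpha$ and $\beta'\supset\beta^{-1}$. The entries of
$(\partial\La)^*$ are obtained from those of $\La^*$ by deleting $2\beta_1^t+D$
and adding $1$ to the others. Therefore
\[
y_i(\La'^*)\ge y_i((\partial\La)^*)\ge y_{i+1}(\La^*)+1,
\]
and these three numbers have the same parity. The first inequality is an equality
for all $i$ exactly when $\La'=\partial\La$. The second is an equality for all
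$i$ exactly when the deleted entry is a largest one.
\end{proof}

Let $[\,\cdot\,]$ denote the truth value, $0$ or $1$, of a statement. For
$u\in\frac12+\mathbb Z$ put
\[
g(\La,\La')=[\La\Rightarrow\La']+[\La'\Rightarrow\La],\qquad
\Theta_u\La=\sum_{\La'\sim\La,\ \|\La'\|=\|\La\|+u}\La' ,
\]
and extend $g$ bilinearly. Note that $g(\La^t,\La'^t)=g(\La,\La')$.

\begin{lemma}\label{gsee}
We have $g(\Theta_u\La,\La')=g(\La,\Theta_{1-u}\La')$.
\end{lemma}

\begin{proof}
Both sides vanish unless $D+D'\in\{0,2\}$. If the bipartition of a term of
$\Theta_u\La$ has $\Delta$ more boxes than that of $\La$, then
$u=2\Delta+\frac12-D$. Put
$F(z)=\sum_\Delta g(\Theta_{2\Delta+1/2-D}\La,\La')z^\Delta$, and define $F'$ by
exchanging $\La$ and $\La'$. We must show that $F(z)=z^{(D+D')/2}F'(z^{-1})$.

If $D+D'=0$, Pieri's rules give
\[
F(z)=\langle EH(z)s_\beta,s_{\alpha'}\rangle\,
\langle EH(z^{-1})s_{\beta'},s_\alpha\rangle=F'(z^{-1}).
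\]
If $D+D'=2$, Pieri's rules and \eqref{comm} give
\begin{align*}
F(z)&=\langle H(z)s_\beta,Es_{\alpha'}\rangle\,
\langle E^\perp s_{\beta'},H(z^{-1})^\perp s_\alpha\rangle\\
&=(1+z)\,\langle E^\perp s_\beta,H(z)^\perp s_{\alpha'}\rangle\,
\langle E^\perp s_{\beta'},H(z^{-1})^\perp s_\alpha\rangle=zF'(z^{-1}).\qedhere
\end{align*}
\end{proof}

\section{Lusztig correspondence}\label{sec3}

For $x\in\overline{\mathbb F}_q^\times\setminus\{\pm1\}$, let $[x]$ be its orbit
under $x\mapsto x^q$ and $x\mapsto x^{-1}$, and write $\#[x]=2d_x$. If $x$ is an
eigenvalue of $s$ of multiplicity $m$, then $[x]$ contributes a factor
$\GL_m(q^{d_x})$ or $\mathrm U_m(q^{d_x})$ to the centralizer of $s$. We put
$\epsilon_x=1$ or $-1$ accordingly. Both $d_x$ and $\epsilon_x$ are unchanged by
$x\mapsto-x$.

Jordan decomposition \cite{L1}, \cite[Chapter 13]{DM} attaches to
$\pi\in\cE(G_n,s)$ a \emph{Lusztig parameter}, which consists of:
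\begin{itemize}
\item a symbol $L_+(\pi)$ of odd defect, for the eigenvalue $1$;
\item a symbol $L_-(\pi)$ of even defect, for the eigenvalue $-1$;
\item a partition $\nu[x]$ of $m$ for each $[x]$, normalized so that $(m)$ labels
the Steinberg character.
\end{itemize}
Both symbols are taken up to transposition. The class $s$ is equivalent to the
following data: the ranks of $L_\pm$, the numbers $|\nu[x]|$, and the type of the
$(-1)$-eigenspace, which is given by the defect of $L_-$ modulo $4$. We define
\begin{equation}\label{ell}
\ell_i(\pi)=\ell_i(L_+(\pi))+\ell_i(L_-(\pi))+\sum_{[x]}d_x\,\nu[x]_i .
\end{equation}
Thus $\sum_i\ell_i(\pi)=n$.

We say that $\pi$ is in \emph{Case (A)} if both symbols have rank zero. Such a
representation is uniform and is determined by the $\nu[x]$. For any $\pi$, let
$\pi_A$ be the representation in Case (A) with the same partitions $\nu[x]$.

\section{Classification of irreducible representations by theta correspondence}
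\label{sec4}

\subsection{Marked representations}
Fix a nontrivial additive character $\psi$ of $\Fq$, and let $\chi$ be the
quadratic character of $\Fq^\times$. For a quadratic space $V$ and a symplectic
space $W$, let $\omega_{V,W}$ be the Weil representation of
$\OO(V)\times\Sp(W)$. As in \cite{MQZ}, it is normalized so that $\OO(V)$ acts by
substitution in the Schr\"odinger model attached to a Lagrangian subspace of $W$.

A \emph{tower} is an element of the Witt group of $\Fq$. There are two even and
two odd towers, and the two towers of the same parity are called
\emph{companions}. We write $\cT\pm a$ for $\cT\pm\langle a\rangle$.

A \emph{marked representation} $e$ is of one of two kinds. In each case we define
a number $N(e)$ and a marked representation $\iota e$.
\begin{itemize}
\item \emph{Symplectic:} a pair $(\pi,\cT)$, with $\pi\in\Irr(\Sp(W))$ and $\cT$
a tower. Here $N(e)=\dim W+\frac12$, and $\iota$ replaces $\cT$ by its companion.
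\item \emph{Orthogonal:} a representation $\sigma\in\Irr(\OO(V))$, with the tower
of $V$. Here $N(e)=\dim V$ and $\iota e=\sigma\otimes\det$.
\end{itemize}
We call $(\pi,\cT)$ and $\sigma$ \emph{partners} if $V\in\cT$ and
$\sigma\otimes\pi\subset\omega_{V,W}$.

The next theorem extends results of Aubert, Michel and Rouquier \cite{AMR} and of
Pan.

\begin{theorem}[{\cite[Theorems 1.1, 1.2 and 1.4]{MQZ}}]\label{mqz}
The set of theta cuspidal marked representations is stable under $\iota$, and
first occurrence defines an involution $\theta$ on it. For $c$ in this set put
$D(c)=N(c)-N(\theta c)+\frac12$.

(i) We have $D(\iota c)=-D(c)$ and $D(\theta c)=1-D(c)$.

(ii) Harish-Chandra theory gives a bijective parametrization
$e=e(c;\alpha,\beta)$ of all marked representations by a theta cuspidal $c$ and a
bipartition. Here $e$ has the kind and the tower of $c$, and
\[
e(c;\es,\es)=c,\qquad N(e)=N(c)+2|\alpha|+2|\beta|,\qquad
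\iota e=e(\iota c;\beta,\alpha).
\]

(iii) Put $\La(e)=(D(c);\alpha,\beta)$. The representations $\omega_{V,W}$ are
multiplicity free, and $e$ and $e'=e(c';\alpha',\beta')$ are partners if and only
if $c'=\theta c$ and $\La(e)\sim\La(e')$.
\end{theorem}

In the notation of \cite{MQZ} one has $D=-\mu$, and the two partitions are listed
in the opposite order. The formula for $\iota e$ is the change of normalization
$\kappa$ mentioned after Theorem 1.2 there. We call $c$ the \emph{support} of
$e$. Note that $N(e)-\|\La(e)\|$ is the same for partners. The defect is odd
exactly when $e$ is symplectic with even tower or orthogonal with odd tower.

Representations of orthogonal groups have Lusztig parameters of a similar shape.
The \emph{active symbol} $L(e)$ is $L_-(\pi)$ if $e=(\pi,\cT)$ with $\cT$ odd. In
all other cases it is the symbol at the eigenvalue $1$. The rest of the Lusztig
parameter is the \emph{passive part}. Both are invariant under $\iota$.

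\begin{theorem}[{\cite[Sections 6 and 7]{P1}}]\label{pan}
Partners have the same passive part, where for odd towers the eigenvalues are
matched by $x\mapsto-x$. Up to transposition, the active symbols of the partners
of $e$ and of $\iota e$ are exactly the symbols $L'$ with $L'\sim L(e)$ or
$L'\sim L(e)^t$.
\end{theorem}

This is the form of Pan's theorem that needs no choice of signs in Jordan
decomposition. The representations it does not distinguish differ by $\det$ or by
conjugation by a similitude, and neither operation changes the set of symbols in
the statement. Theorems \ref{mqz} and \ref{pan} hold for all odd $q$; see also
\cite{P2}.

\subsection{Reduction}
Let $(\pi,\cT)$ have support $c$. Write $\La_\cT(\pi)$ for its symbol and
$D_\cT(\pi)$ for its defect. The map $(\theta\iota)^2$ preserves the kind, raises
the defect by $2$, and replaces the tower by its companion. Put
$j=\lfloor D(c)/2\rfloor$. Then $(\theta\iota)^{-2j}c$ is symplectic, of defect
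$1$ or $0$. Its underlying representation $\pi_\cT$ is the \emph{reduction} of
$\pi$ along $\cT$.

\begin{proposition}\label{red}
(i) The symbols $\La(e)$ and $L(e)$ lie in the same family. The Lusztig parameter
of $\pi_\cT$ is that of $\pi$, with the active symbol replaced by one of rank
zero.

(ii) Fix an odd tower $\cT$. Then $\pi\mapsto(\pi_\cT,\La_\cT(\pi))$ is a
bijection onto the pairs $(\pi_0,\La)$ with $\rk\,L_-(\pi_0)=0$ and $\La$ of even
defect. If $\cT$ runs over both even towers, then
$(\pi,\cT)\mapsto(\pi_\cT,\La_\cT(\pi))$ is a bijection onto the pairs with
$\rk\,L_+(\pi_0)=0$ and $\La$ of odd defect.

(iii) The class of $D_\cT(\pi)$ modulo $4$ depends only on $\cT$ and the Lusztig
series of $\pi$. It is the same for the two odd towers and different for the two
even towers.
\end{proposition}

\begin{proof}
(i) Among the partners of $e$ and $\iota e$, choose $e_0$ with $N(e_0)$ least.
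By Theorem \ref{mqz} and Lemma \ref{low},
\[
N(e)-N(e_0)=y_1(\La(e))-\tfrac12,\qquad y_i(\La(e_0))=y_{i+1}(\La(e))+1 .
\]
By Theorem \ref{pan} the same equations hold with $L$ in place of $\La$. Induction
on $i$, for all $e$ at once, gives $y_i(\La(e))=y_i(L(e))$.

Passing repeatedly to the smallest partner joins $e$ to its support. So
$\pi_\cT$ has the passive part of $\pi$, and its active symbol has rank zero.

(ii) By (i), $\rk\,L_-(\pi_0)=0$ means that $\pi_0$ is theta cuspidal of defect
$0$ in both odd towers. Likewise $\rk\,L_+(\pi_0)=0$ means that it is theta
cuspidal of defect $1$ in exactly one even tower. Now use Theorem \ref{mqz}(ii)
and the bijectivity of $(\theta\iota)^2$.

(iii) The second sentence follows from $D(\iota c)=-D(c)$. By (i), the series of
$\pi_\cT$ depends only on that of $\pi$ and on the parity of $\cT$.

Let $\cT$ be even, and let $\cT_1$ be the tower in which $\pi_\cT$ has defect $1$.
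Then $D_\cT(\pi)\equiv1\pmod4$ if and only if $\cT=\cT_1$. The representation
$\theta(\pi_\cT,\cT_1)$ of $\OO(V)$ has an active symbol of rank zero, so its
semisimple class has no eigenvalue $1$. The type of $V$ is then determined by the
other eigenvalues and the type of the $(-1)$-eigenspace. By Theorem \ref{pan},
$\cT_1$ is determined by the series of $\pi$.

For odd towers put $\zeta(e)=\chi(-1)^n\pi(-1)/\pi(1)$ if $e=(\pi,\cT)$ with
$\pi\in\Irr(G_n)$, and $\zeta(e)=\sigma(-1)/\sigma(1)$ if $e=\sigma$. The
Schr\"odinger model shows that partners have the same $\zeta$. The involution
$\iota$ fixes $\zeta$ in the symplectic kind and changes its sign in the
orthogonal kind. Hence $\zeta(\pi)=(-1)^{D_\cT(\pi)/2}\zeta(\pi_\cT)$. The claim
follows, because central characters are constant on Lusztig series.
\end{proof}

\section{The Gan--Gross--Prasad problem for all odd $q$}\label{sec5}

\subsection{Fourier--Jacobi and Bessel coefficients}
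Let $\omega_a$ be the Heisenberg--Weil representation with central character
$\psi(a\,\cdot)$. On $\Sp(W)$ it equals $\omega_{\langle a\rangle,W}$, and its
dual is $\omega_{-a}$.

For $k\ge1$, let $N_k\subset G_n$ be the unipotent radical of the parabolic
subgroup with Levi factor $\GL_1^k\times G_{n-k}$. It maps onto the product of
$\Fq^{k-1}$ (the simple root coordinates of $\GL_k$) and the Heisenberg group
attached to $G_{n-k}$. Let $\omega_{k,a}$ be the pullback of
$\psi^{\otimes(k-1)}\otimes\omega_a$ to $G_{n-k}N_k$. Put $N_0=1$ and
$\omega_{0,a}=\omega_a$. Define
\[
\FJ_{k,a}(\pi)=\mathrm{Hom}_{N_k}(\omega_{k,a},\pi),\qquad
I_{k,a}(\pi')=\Ind_{G_{n-k}N_k}^{G_n}(\pi'\otimes\omega_{k,a}).
\]
These depend only on the square class of $a$. For $\pi\in\Irr(G_n)$ and
$\pi'\in\Irr(G_{n'})$ put
\[
m_a(\pi,\pi')=\langle\pi,I_{n-n',a}\pi'\rangle\quad(n\ge n'),\qquad
m_a(\pi,\pi')=m_{-a}(\pi',\pi)\quad(n\le n').
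\]
The two definitions agree when $n=n'$.

Next let $V=V_0\oplus\langle a\rangle\oplus\mathbb H^k$, where $\mathbb H$ is the
hyperbolic plane. Let $v_1,\dots,v_k$ be a basis of a maximal isotropic subspace
of $\mathbb H^k$, and let $v_{k+1}\in\langle a\rangle$ have norm $a$. The subgroup
of $\OO(V)$ acting unitriangularly on $(v_1,\dots,v_{k+1})$ is $\OO(V_0)N'_k$,
with $N'_k$ unipotent. Let $\psi_k$ be its character given by $\psi$ of the sum
of the superdiagonal entries. The Bessel coefficient
$B(\sigma)=\mathrm{Hom}_{N'_k}(\psi_k,\sigma)$ is a representation of $\OO(V_0)$.
In both constructions, conjugation by a torus shows that the superdiagonal
coordinates may be rescaled freely.

The following computation is a finite field case of the transfer of Whittaker
models in \cite{GZ}. We give the proof to show that it needs no bound on $p$.

\begin{lemma}\label{jac}
(i) Let $k\ge1$ and $\dim W=\dim W_0+2k$. If
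$V=V_0\oplus\langle a\rangle\oplus\mathbb H^{k-1}$, then
\[
\FJ_{k,a}(\omega_{V,W})\cong
\Ind_{\OO(V_0)N'_{k-1}}^{\OO(V)}(\omega_{V_0,W_0}\otimes\psi_{k-1}).
\]
If there is no such $V_0$, the left side is zero.

(ii) Let $k\ge0$ and $V=V_0\oplus\langle a\rangle\oplus\mathbb H^k$. If
$\dim W=\dim W_0+2k$, then $B(\omega_{V,W})\cong I_{k,a}(\omega_{V_0,W_0})$. If
$\dim W<2k$, the left side is zero.
\end{lemma}

\begin{proof}
For $k=0$, part (ii) says that $\omega_{V,W}$ restricts to
$\omega_{V_0,W}\otimes\omega_a$. Let $k\ge1$. Let $U$ be the space on which the
coefficient is taken and $U'$ the other space. Write $U=X\oplus U_1\oplus X^*$,
with $X$ isotropic of dimension $k$.

In the mixed model, the Weil representation consists of the functions from
$(U')^k$ to the Weil representation of the pair $(U_1,U')$. The unitriangular
subgroup of $\GL(X)$ acts only on the variable $w=(w_1,\dots,w_k)$. The unipotent
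radical of the stabilizer of $X$ preserves the fibre over each $w$. Its subgroup
fixing $X^\perp$ pointwise acts by the character given by the Gram matrix of $w$.
The element attached to $(u_i)\in U_1^k$ acts by the Heisenberg operator of
$\sum u_i\otimes w_i$.

Suppose that $w_i=\sum_{j<i}b_jw_j$ for some $i<k$. The substitutions
$w_{i+1}\mapsto w_{i+1}+b(w_i-\sum b_jw_j)$ then act trivially on the fibre over
$w$, while the prescribed character is nontrivial on them. So only tuples with
$w_1,\dots,w_{k-1}$ independent contribute.

In (i), the Gram matrix must be $\mathrm{diag}(0,\dots,0,a)$. Such tuples exist
exactly when $V_0$ exists, and by Witt's theorem they form one $\OO(V)$-orbit. The
coefficient is therefore induced from the subgroup $\OO(V_0)N'_{k-1}$ acting
unitriangularly on $w$, and the character of the unitriangular group becomes
$\psi_{k-1}$. Put $Y=\langle w_1,\dots,w_{k-1}\rangle$. In the fibre, the
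coinvariants under $Y\otimes W_0$ are
$\omega_{Y^\perp/Y,W_0}=\omega_{V_0,W_0}\otimes\omega_a$, with trivial action of
$N'_{k-1}$. The Heisenberg group of $W_0$ acts on the second factor, which is
removed by $\FJ_{k,a}$. This proves (i).

In (ii), the Gram matrix must vanish. The prescribed character of $U_1^k$ is
$\psi((u_k,v_{k+1}))$, and it must be trivial whenever $\sum u_i\otimes w_i=0$. So
$w_1,\dots,w_k$ are independent and span an isotropic subspace $Y$. Such tuples
exist exactly when $\dim W\ge2k$, and they form one $\Sp(W)$-orbit. The
coefficient is therefore induced from $\Sp(W_0)N_k$.

Realize the fibre $\omega_{U_1,W}$ in the mixed model for $Y$, as functions from
$U_1^k$ to $\omega_{U_1,W_0}$. The prescribed character selects the single point
$(0,\dots,0,\pm v_{k+1})$. The fibre there is $\omega_{V_0,W_0}\otimes\omega_a$,
and $N_k$ acts on the second factor through its Heisenberg quotient. Together with
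the character of the unitriangular group, this gives
$\omega_{V_0,W_0}\otimes\omega_{k,a}$.
\end{proof}

Let $e,e'$ be marked representations of the same kind, with towers of opposite
parity. In the symplectic kind put
\[
M\big((\pi,\cT),(\pi',\cT-a)\big)=m_a(\pi,\pi').
\]
In the orthogonal kind, let $M(e,e')$ be the multiplicity of the representation
of the smaller group in the Bessel coefficient of the other. Then $M$ is
symmetric. Let $\Theta_ue$ be the sum of the partners $e_1$ of $e$ with
$N(e_1)=N(e)+u$. We have
\begin{equation}\label{rel}
M(\iota e,\iota e')=M(e,e'),\qquad M(\Theta_ue,e')=M(e,\Theta_{1-u}e'),
\end{equation}
where in the second identity $e$ and $e'$ are of different kinds.

The first identity is clear. For the second, we may assume by symmetry that
$e=\sigma$ lives on $V$ and $e'=(\pi',\cT')$ on $W'$. The two lifts live on spaces
$W$ and $V'$ with $\dim V'-\dim V=\dim W'-\dim W+1$. Both are zero if the
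dimension prescribed for $W$ is odd. Otherwise take the multiplicity of
$\sigma\otimes\pi'$ in Lemma \ref{jac}, using (i) if $\dim W>\dim W'$ and (ii) if
$\dim W\le\dim W'$. The vanishing statements of the lemma cover the cases where
$V'$ or $W$ does not exist.

\subsection{The eigenvalues $\pm1$}

\begin{theorem}\label{ggp}
For $\pi\in\cE(G_n,s)$ and $\pi'\in\cE(G_{n'},s')$,
\begin{equation}\label{formula}
m_a(\pi,\pi')=m_a(\pi_A,\pi'_A)\sum_{\cT,\cS}
\big[\La_\cT(\pi)\Rightarrow\La_{\cT-a}(\pi')\big]\,
\big[\La_\cS(\pi'_{\cT-a})\Rightarrow\La_{\cS+a}(\pi_\cT)\big],
\end{equation}
where $\cT$ and $\cS$ run over the even towers. Only one pair $(\cT,\cS)$ can
contribute, and this pair depends only on $a$, $s$ and $s'$.
\end{theorem}

\begin{proof}
Throughout, $e$ has an even tower and support $c$, and $e'$ has an odd tower and
support $c'$.

\textbf{Step 1: a second solution of \eqref{rel}.} The infinite dihedral group
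generated by $\iota$ and $\theta$ acts on defects by $D\mapsto-D$ and
$D\mapsto1-D$. This action is simply transitive on ordered pairs of adjacent
integers. If $c,c'$ are of the same kind and $|D(c)-D(c')|=1$, put
$C(c,c')=M(wc,wc')$, where $w$ takes $(D(c),D(c'))$ to $(1,0)$. Otherwise put
$C(c,c')=0$. Then $C$ is invariant under the diagonal action. Define
\[
M'(e,e')=C(c,c')\,g(\La(e),\La(e')).
\]
By Theorem \ref{mqz} and Lemma \ref{gsee}, $M'$ satisfies \eqref{rel}. So does
$M''=M-M'$. By construction, $M''(e,e')=0$ when $\La(e)=(\pm1;\es,\es)$ and
$\La(e')=(0;\es,\es)$.

\textbf{Step 2: $M''=0$.} Let $f$ be a marked representation with
$u=u(\La(f))>0$, and let $f_0$ be its smallest partner. By Lemma \ref{low},
$\Theta_uf_0$ is the sum of $f$ and of terms of the same size with a larger value
of $u(\cdot)$. Descending induction on $u$ shows that $f$ is a linear combination
of elements $\Theta_vf_1$ with $v\ge\frac12$ and $\|\La(f_1)\|=\|\La(f)\|-v$.
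Whenever $\|\La(f)\|>0$, this applies to $f$ or to $\iota f$.

Suppose first that $\|\La(e)\|\le\frac12$, and use induction on $\|\La(e')\|$. If
this is zero, Step 1 applies. Otherwise, after applying $\iota$ to both arguments
if necessary, $M''(e,e')$ is a combination of terms
\[
M''(e,\Theta_vf_1)=M''(\Theta_{1-v}e,f_1),\qquad v\ge\tfrac12 .
\]
The symbols in $\Theta_{1-v}e$ have size at most $1$, hence at most $\frac12$. So
these terms vanish by induction.

For general $e$ use induction on $\|\La(e)\|$. Expand $e$ or $\iota e$ in the same
way, and use $M''(\Theta_vf_1,e')=M''(f_1,\Theta_{1-v}e')$.

\textbf{Step 3: the formula.} Write out $M=M'$ for $e=(\pi,\cT)$ and
$e'=(\pi',\cT-a)$. If $\La(e)\Rightarrow\La(e')$, then $w=(\theta\iota)^{-2j}$
with $j=\lfloor D(c)/2\rfloor=\lfloor D(c')/2\rfloor$. The difference of the
towers is unchanged by $w$, so $C(c,c')=m_a(\pi_\cT,\pi'_{\cT-a})$. The term
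$\La(e')\Rightarrow\La(e)$ is the same term for $(\iota e,\iota e')$. Hence
\[
m_a(\pi,\pi')=\sum_{\cT\text{ even}}
\big[\La_\cT(\pi)\Rightarrow\La_{\cT-a}(\pi')\big]\,m_a(\pi_\cT,\pi'_{\cT-a}).
\]
Apply this identity again to $m_{-a}(\pi'_{\cT-a},\pi_\cT)$. By Proposition
\ref{red}(i), two successive reductions give $\pi'_A$ and $\pi_A$. This proves
\eqref{formula}.

A nonzero term requires $D_\cT(\pi)=D_{\cT-a}(\pi')+1$ and
$D_\cS(\pi'_{\cT-a})=D_{\cS+a}(\pi_\cT)+1$. By Proposition \ref{red}(iii), these
equations modulo $4$ determine $\cT$ and $\cS$ from the two series.
\end{proof}

\subsection{Case (A)}
Formulas of the following type were obtained by other methods in \cite{W2,LMS}.

\begin{proposition}\label{caseA}
Let $\rho$ and $\rho'$ be in Case (A), with partitions $\nu[x]$ and $\nu'[x]$. Then
\[
m_a(\rho,\rho')=\Big|\prod_{[x]}\sum_\kappa\epsilon_x^{|\kappa|}\Big|,
\]
where $\kappa$ runs over the partitions such that $\nu[x]/\kappa$ and
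$\nu'[-x]/\kappa$ are horizontal strips.
\end{proposition}

\begin{proof}
Extend $m_a$ bilinearly. Let $T\subset G_k$ be the cyclic maximal torus of order
$q^k-\epsilon$, where $\epsilon=\pm1$, and let $\chi_T$ be its quadratic
character. For a character $\eta$ of $T$ define, by Lusztig induction,
\[
P_\eta f=(-1)^{k-1}\epsilon\,R_{T\times G_m}^{G_{m+k}}(\eta\otimes f),
\]
and let $P_\eta^*$ be the adjoint. Products of these operators applied to
$\mathbf 1$ are the Deligne--Lusztig characters, with the signs that make their
degrees positive. Let $\mathcal A$ be the rational span of the representations in
Case (A).

\textbf{Step 1: padding.} Let $f,f'\in\mathcal A$, and let $Q,Q'$ be products of
operators $P_\eta$ with $\eta$ trivial. We claim that
\begin{equation}\label{pad}
m_a(Qf,Q'f')=m_a(f,f').
\end{equation}
Indeed, $\La\Rightarrow(0;\es,\es)$ holds exactly for the Steinberg symbols
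$(1;\es,(1^j))$, and each of these is alone in its family up to transposition.
Suppose that $L_-(\pi)$ and $L_-(\pi')$ have rank zero. By \eqref{formula},
$m_a(\pi,\pi')$ equals $m_a(\pi_A,\pi'_A)$ if $L_+(\pi)$ and $L_+(\pi')$ are both
Steinberg symbols, and it vanishes otherwise. Under Jordan decomposition, $Qf$
is the product of $f$ with a unipotent Deligne--Lusztig character, signed to have
positive degree. The latter contains the Steinberg character once. This proves
\eqref{pad}.

\textbf{Step 2: a commutation relation.} For every class function $f$,
\begin{equation}\label{diff}
\omega_a\cdot(P_\eta-P_{1_T})f=\epsilon\,(P_{\eta\chi_T}-P_{\chi_T})(\omega_a f).
\end{equation}
Recall that $\omega_a$ is multiplicative on orthogonal direct sums, and that
$\omega_a(\gamma)=\chi((-1)^m\det(\gamma-1))$ if $\gamma\in G_m$ has no eigenvalue
$1$ \cite{Ger,Th}. In particular $\omega_a(t)=\epsilon\chi_T(t)$ for $1\ne t\in T$.
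It therefore suffices to prove
$\omega_a\cdot R_L^G(\phi)=R_L^G(\omega_a|_L\cdot\phi)$, where $G=G_{m+k}$,
$L=T\times G_m$, and $\phi$ vanishes on $\{1\}\times G_m$.

Evaluate both sides at an element with Jordan decomposition $\gamma u$. By the
character formula \cite[Proposition 12.2]{DM}, each side is a sum of Lusztig
inductions from $C_{L'}(\gamma)$ to $C_G(\gamma)$, over the conjugates $L'$ of $L$
containing $\gamma$. Only those $L'$ in which $\gamma$ has a nontrivial torus
component contribute. That component has no eigenvalue $1$. Hence the symplectic
group of $\ker(\gamma-1)$ is a direct factor of both $C_G(\gamma)$ and
$C_{L'}(\gamma)$. For unipotent $v\in C_G(\gamma)$, the value $\omega_a(\gamma v)$
depends only on the component of $v$ in this factor. Multiplication by this
function therefore commutes with the induction, which proves \eqref{diff}.

\textbf{Step 3: a recursion.} Let $\eta^2\ne1$, and let $f,f'\in\mathcal A$ be
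homogeneous. Choose $Q,Q'$ as in Step 1 so that $Qf$ and $P_\eta Q'f'$ live on the
same group. The Mackey formula with a torus \cite[Theorem 11.13]{DM} gives
$P^*_{\chi_T}Qf=0$ and $P^*_{\eta\chi_T}Qf=QP^*_{\eta\chi_T}f$. Apply \eqref{diff}
to $Q'f'$, pair with $Qf$, and use \eqref{pad}. We obtain
\begin{equation}\label{rec}
m_a(f,P_\eta f')=m_a(f,f')+\epsilon\,m_a(P^*_{\eta\chi_T}f,f').
\end{equation}

Jordan decomposition identifies $\mathcal A$ isometrically with the tensor
product, over the orbits $[x]$, of copies of the ring of symmetric functions, in
the following way. If $k=jd_x$, $\epsilon=\epsilon_x^j$, and $\eta$ is dual to $x$,
then $P_\eta$ is multiplication by $p_j[x]$. The representation $\rho$ corresponds
to $\pm\prod_{[x]} s_{\nu[x]}$. Note that $\eta\chi_T$ is dual to $-x$.

Let $J$ be the ring automorphism $p_j[x]\mapsto\epsilon_x^jp_j[-x]$, and let
$H^\perp$ be the product of the operators $H(1)^\perp$ over all $[x]$. By
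\eqref{comm}, the form $\langle JH^\perp f,H^\perp f'\rangle$ also satisfies
\eqref{rec}. It equals $1$ when $f$ is a monomial in the power sums and
$f'=\mathbf 1$. So does $m_a(f,\mathbf 1)=m_{-a}(\mathbf 1,f)$, by \eqref{rec}.
Hence the two forms coincide. Pieri's rule now gives the stated formula up to
sign, and $m_a(\rho,\rho')\ge0$.
\end{proof}

\section{Calculation of first descents}\label{sec6}

\begin{theorem}\label{first}
Let $\pi\in\cE(G_n,s)$.

(i) If $\pi'\in\cE(G_{n'},s')$ and $m_a(\pi,\pi')\ne0$, then
$\ell_i(\pi')\ge\ell_{i+1}(\pi)$ for all $i$. Hence $n'\ge n-\ell_1(\pi)$.

Call $(a,\pi')$ a \emph{first descent} of $\pi$ if in addition
$n'=n-\ell_1(\pi)$.

(ii) First descents exist. For each of them $m_a(\pi,\pi')=1$ and
$\ell_i(\pi')=\ell_{i+1}(\pi)$ for all $i$. Every eigenvalue of $s'$ other than
$\pm1$ is the negative of an eigenvalue of $s$.

(iii) Fix $a$, $s$ and $s'$. If $(a,\pi')$ is a first descent of $\pi$, then each
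of $\pi$ and $\pi'$ determines the other.
\end{theorem}

\begin{proof}
Suppose that $m_a(\pi,\pi')\ne0$, and let $(\cT,\cS)$ be the contributing pair in
Theorem \ref{ggp}. Put
\[
\La=\La_\cT(\pi),\quad\La'=\La_{\cT-a}(\pi'),\quad
\Sigma=\La_{\cS+a}(\pi_\cT)^t,\quad\Sigma'=\La_\cS(\pi'_{\cT-a})^t .
\]
Then $\La\Rightarrow\La'$ and $\Sigma\Rightarrow\Sigma'$. By Proposition
\ref{red}(i), these four symbols lie in the families of $L_+(\pi)$, $L_-(\pi')$,
$L_-(\pi)$ and $L_+(\pi')$, respectively. By Proposition \ref{caseA},
$\nu'[-x]\supset\overline{\nu[x]}$ for every $x$. Now (i) follows from Lemma
\ref{inter} and \eqref{ell}. Moreover, $n'=n-\ell_1(\pi)$ holds if and only if
\begin{equation}\label{eq}
\La\text{ and }\Sigma\text{ are oriented},\qquad\La'=\partial\La,\qquad
\Sigma'=\partial\Sigma,\qquad\nu'[-x]=\overline{\nu[x]}\ \text{ for all }x.
\end{equation}
In that case the only partition $\kappa$ in Proposition \ref{caseA} is
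$\overline{\nu[x]}$, so $m_a(\pi,\pi')=1$. This proves (ii) except for existence.

For existence, choose an even tower $\cT$ such that $\La=\La_\cT(\pi)$ is oriented.
Then choose an odd tower $\cU$ such that $\Sigma=\La_\cU(\pi_\cT)^t$ is oriented.
Let $\rho'$ be the representation in Case (A) with $\nu'[-x]=\overline{\nu[x]}$.
By Proposition \ref{red}(ii) there is a pair $(\pi'',\cS)$, with $\cS$ even, whose
reduction is $\rho'$ and whose symbol is $(\partial\Sigma)^t$. Define $a$ by
$\cU=\cS+a$. Since $\rk\,L_-(\pi'')=0$, the same proposition gives $\pi'$ with
$\pi'_{\cT-a}=\pi''$ and $\La_{\cT-a}(\pi')=\partial\La$. By \eqref{formula} and
\eqref{eq}, $(a,\pi')$ is a first descent.

In (iii) the pair $(\cT,\cS)$ is fixed, by Theorem \ref{ggp}. Applying Proposition
\ref{red}(ii) twice shows that $\pi$ is determined by $(\La,\Sigma,\nu)$, and
$\pi'$ by $(\La',\Sigma',\nu')$. By \eqref{eq} the first triple determines the
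second. Conversely, $s$ gives $\rk\,\La$, $\rk\,\Sigma$ and all $|\nu[x]|$. These
give the lengths of the deleted columns and rows, so the second triple determines
the first.
\end{proof}

\section{Proof of main results}\label{sec7}

\subsection{Wavefront sets}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $(\pi_j)$ be a descent sequence of $\pi$ of index $\bk$. Repeated use of
Theorem \ref{first}(i) gives
\[
n-k_1-\dots-k_j=\sum_i\ell_i(\pi_j)\ge\sum_{i>j}\ell_i(\pi).
\]
Thus $\bk\le\ell(\pi)$. By Theorem \ref{first}(ii), successive first descents
attain equality.

Let $W_n$ be the Weyl group of $G_n$. Write $\Phi(\bk)$ for its representation
with bipartition $((k_1,k_3,\dots),(k_2,k_4,\dots))$, where $((n),\es)$ labels the
trivial representation. Its $b$-invariant is $\sum_i(i-1)k_i$.

We use Lusztig's description of the wavefront set \cite[Sections 10 and 11]{L2},
which holds for every odd $q$ by \cite{GM} and \cite[Section 14]{T}. Let $W_s$ be
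the Weyl group of the connected centralizer of $s$. Let $\Phi_s$ be its special
representation in the family of the Alvis--Curtis dual of the unipotent character
attached to $\pi$. Then the Springer representation of $\cO_\pi$ with trivial
local system is the unique constituent of $\Ind_{W_s}^{W_n}\Phi_s$ having the same
$b$-invariant as $\Phi_s$. Here the regular orbit corresponds to the trivial
representation.

The group $W_s$ has a factor of type $B$, a factor of type $D$, and $d_x$ symmetric
groups for each $[x]$. Attach to these the sequences $\ell(L_+)$, $\ell(L_-)$ and
$\nu[x]$. Each factor lies in a group $W_m$. If $\bk$ is its sequence, then the
corresponding factor of $\Phi_s$ occurs in the restriction of $\Phi(\bk)$ and has
$b$-invariant $\sum(i-1)k_i$. For types $B$ and $D$ this is the description of
special symbols in Section \ref{sec2}. For symmetric groups it holds because the
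Littlewood--Richardson coefficient $c_{\alpha\beta}^{\alpha\cup\beta}$ is $1$.

Since also $c_{\alpha\alpha'}^{\alpha+\alpha'}=1$, the representation
$\Phi(\bk+\bk')$ occurs in the induction of $\Phi(\bk)\otimes\Phi(\bk')$. By
\eqref{ell}, $\Phi(\ell(\pi))$ therefore occurs in $\Ind_{W_s}^{W_n}\Phi_s$, and it
has the required $b$-invariant. So it is the Springer representation of $\cO_\pi$.

Let $\mu$ be the partition of $\cO_\pi$. The Springer correspondence in type $C$
\cite[Section 13.3]{C} sends $\mu$ to $\Phi(\bk)$, where $\bk$ is obtained by
halving the even parts and replacing each successive pair of odd parts
$(2j+1,2j+1)$ by $(j,j+1)$. These pairs are the only ascents of $\bk$. As
$\bk=\ell(\pi)$, the theorem follows.
\end{proof}

\begin{lemma}\label{order}
If $\ell(\pi)<\ell(\pi')$, then $\cO_\pi<\cO_{\pi'}$.
\end{lemma}

\begin{proof}
Let $S_j$ and $S'_j$ be the partial sums of the partitions of the two orbits. By
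the preceding proof, the partial sums of $\ell(\pi)$ are $\lfloor S_j/2\rfloor$,
and similarly for $\pi'$. So the orbits are distinct, and $S_j\le S'_j$ whenever
$S_j$ is even. If $S_j$ is odd, then $S_{j\pm1}$ are even and
$2S_j=S_{j-1}+S_{j+1}\le S'_{j-1}+S'_{j+1}\le2S'_j$.
\end{proof}

\subsection{Multiplicity one}

\begin{proof}[Proof of Theorem \ref{main2}]
By definition,
\begin{equation}\label{paths}
\langle\pi,\Gamma_\bd\rangle=\sum\prod_{i=1}^h m_{a_i}(\pi_{i-1},\pi_i),
\end{equation}
where the sum is over the sequences with $\pi_0=\pi$ and
$\pi_i\in\cE(G_{n_i},s_i)$ for $0\le i\le h$. A nonzero term is a descent sequence
of index $\bk$, so $\bk\le\ell(\pi)$.

Suppose that $\bk=\ell(\pi)$. By Theorem \ref{first}(ii) and induction on $i$,
every step of a nonzero term is a first descent, and the term equals $1$. By
Theorem \ref{first}(iii), $\pi_{i-1}$ is determined by $\pi_i$ and $\bd$. Since
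$\pi_h=\mathbf 1$, the datum $\bd$ determines the whole sequence, including $\pi$.
This proves (i).

For (ii), take successive first descents of $\pi$, and let $\bd$ record their
elements $a_i$ and their Lusztig series. Then $\bd$ has index $\ell(\pi)$, and
$\pi$ occurs in $\Gamma_\bd$ by \eqref{paths}. Apply (i) and Lemma \ref{order}.
\end{proof}

\subsection{Decomposition matrices}

\begin{proof}[Proof of Theorem \ref{main3}]
Since $r$ is odd, the last assertion of Theorem \ref{first}(ii) gives the
following.
\begin{itemize}
\item[$(*)$] If $\pi\in\mathcal B$ occurs in $\Gamma_\bd$ and $\bd$ has index
$\ell(\pi)$, then all classes $s_i$ in $\bd$ have order prime to $r$.
\end{itemize}
For $s$ of order prime to $r$, let $\pr_s^{(r)}$ be the sum of the $\pr_{s'}$ over
the classes $s'$ whose $r'$-part is $s$. By Brou\'e and Michel
\cite[Theorem 2.2]{BM}, this is the projection onto a union of $r$-blocks.

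Let $\pi\in\mathcal B$, and choose $\bd$ as in Theorem \ref{main2}(ii). By $(*)$ we
may define
\[
\Psi_\pi=\pr^{(r)}_{s_0}\,I_{k_1,a_1}\,\pr^{(r)}_{s_1}\cdots I_{k_h,a_h}(\mathbf 1)
=\sum_{\bd'}\Gamma_{\bd'} .
\]
Here $\bd'$ runs over the data with the same $a_i$ and $n_i$ whose classes have
$r'$-parts $s_i$. Characters of projective modules remain so under inflation
across the $p$-group $N_k$, tensor products, induction and block projection. Hence
$\Psi_\pi$ is the character of a projective module.

Let $\pi'\in\mathcal B$ occur in a summand $\Gamma_{\bd'}$. Then
$\ell(\pi')\ge\ell(\pi)$. If equality holds, then $\bd'=\bd$ by $(*)$, and so
$\pi'=\pi$. Thus $\pi$ occurs once in $\Psi_\pi$, and by Lemma \ref{order} every
other constituent in $\mathcal B$ has a strictly larger wavefront set.

Exactly one indecomposable projective summand of $\Psi_\pi$ contains $\pi$. Let
$\varphi_\pi$ be the corresponding irreducible Brauer character. By Brauer
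reciprocity, $\varphi_\pi$ occurs once in the reduction of $\pi$ modulo $r$. It
occurs in the reduction of another $\pi'\in\mathcal B$ only if
$\cO_{\pi'}>\cO_\pi$. In particular $\pi\mapsto\varphi_\pi$ is injective.

Finally, $r$ is a good prime and does not divide the order of the centre. So
$\mathcal B$ is a basic set, by \cite[Theorem A]{Ge}. Its cardinality is then the
number of irreducible Brauer characters, and the map is bijective.
\end{proof}

\end{document}
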